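\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\even}{\mathrm{even}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A Poincar\'e--Birkhoff theorem for closed symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a Hamiltonian diffeomorphism with finitely many fixed points we attach a real number $\Theta$, its twist, which lifts the signed sum of their mean indices. On any closed symplectic manifold with torsion-free fundamental group we prove that, counted with multiplicity, there are at least $|\Theta|p-C$ orbits of each prime period $p$, and that the $k$-th iterate has at least $2|\Theta|k-2C$ fixed points for every $k$. The first bound is the Poincar\'e--Birkhoff count, and its slope is sharp in every dimension. On $\CP^n$ a second twist condition forces the number of periodic orbits to have upper growth rate at least quadratic. The main tool is a Lefschetz formula for the image of the Floer differential.
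\end{abstract}

\maketitle

\section{Introduction}

Let $\psi$ be the map of the unit sphere which turns the circle at height $z$ through the angle $2\pi\alpha(z)$, where $\alpha\colon[-1,1]\to(0,1)$ is smooth. Its only fixed points are the poles. If $\alpha(1)\ne\alpha(-1)$, each rational number between these two values is the rotation number of a circle of periodic points. By the Poincar\'e--Birkhoff theorem, the symmetry of $\psi$ has little to do with this: an area preserving map with the same rotation at the poles has two orbits for each such rational number. Thus it has at least
\begin{equation}\label{pb}
2|\alpha(1)-\alpha(-1)|\,p-O(1)
\end{equation}
orbits of each prime period $p$, and its number of orbits of period at most $T$ grows at least quadratically in $T$, \cite{ne}. Twisting of this kind is the source of the periodic points in the following theorem.

\begin{thm}[Franks, \cite{f1,f2}]\label{franks}
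An area preserving homeomorphism of $S^2$ with more than two periodic points has infinitely many.
\end{thm}

Franks and Handel \cite{fh} and Le Calvez \cite{lc} added information on the growth of these periodic points. Collier, Kerman, Reiniger, Turmunkh and Zimmer \cite{ckrtz} gave a symplectic proof of Theorem \ref{franks} for smooth maps, and proposed both it and the growth results as models for statements in higher dimensions. Their argument starts from the resonance relations of Ginzburg and Kerman \cite{gk}. For a map of $S^2$ with two periodic points, these say that the two mean indices add up to zero modulo $4$, which expresses the absence of twist.

The qualitative part of this program has since advanced considerably. Shelukhin \cite{sh} extended Theorem \ref{franks}, with fixed points counted homologically, to monotone manifolds with semisimple quantum homology; see also \cite{al}. Other criteria for infinitely many periodic points, valid on all closed symplectic manifolds, appear in \cite{bswx}, and twist conditions in $\R^{2n}$ are studied in \cite{ma}. Like the proof of the Conley conjecture \cite{gi}, these arguments provide about one new orbit for each large prime, and so about $T/\log T$ orbits of period at most $T$. To our knowledge, no analogue of \eqref{pb} has been published for general closed manifolds of dimension greater than two. We establish one here, together with a bound for composite iterates.

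Let $(M,\omega)$ be a closed symplectic manifold of dimension $2n$ and minimal Chern number $N$, and let $\phi$ be the time one map of a Hamiltonian $H$. We assume that $\pi_1(M)$ is torsion-free, for instance trivial, and we count only contractible periodic points. If $\phi$ is nondegenerate, define its \emph{twist} by
\begin{equation}\label{twist}
\Theta(\phi)=\sum_{x\in\Fix(\phi)}\ind(x)\big(\Delta(x)-\mu(x)\big)-\big(\rk\partial|_{\odd}-\rk\partial|_{\even}\big).
\end{equation}
Here $\ind$, $\Delta$ and $\mu$ are the Lefschetz, mean and Conley--Zehnder indices, and $\partial$ is the Floer differential. In Section \ref{count} we extend the definition to all $\phi$ with finitely many fixed points, and show that
\begin{equation}\label{cong}
\Theta(\phi)=\sum_{x\in\Fix(\phi)}\ind(x)\Delta(x)\mod 2N.
\end{equation}
This is an equality of real numbers if $c_1$ vanishes on $\pi_2(M)$.

The twist can often be read off from the linearization. Suppose that at each fixed point $D\phi_x$ is a sum of rotations of symplectic planes through angles $2\pi\theta_j(x)$, with $0<\theta_j(x)<1$. Then $\partial=0$ for reasons of parity, and
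$$
|\Theta(\phi)|=\Big|\sum_{x,j}\big(2\theta_j(x)-1\big)\Big|.
$$
In particular, $|\Theta(\psi)|=2|\alpha(1)-\alpha(-1)|$.

For an isolated orbit $O\subset\Fix(\phi^k)$ of $\phi$, let the \emph{multiplicity} $m_k(O)$ be the dimension of the rational local Floer homology of $\phi^k$ at a point of $O$. It equals one if this point is nondegenerate. Let $\nu(O)$ be the number of distinct primes dividing the minimal period of $O$.

\begin{thm}\label{main}
Suppose that $\phi$ has finitely many fixed points. There is a constant $C$, depending only on the germs of $\phi$ at these points, such that for every $k\ge1$ either $\Fix(\phi^k)$ is infinite or
\begin{equation}\label{ineq}
\sum_{O\subset\Fix(\phi^k)\smallsetminus\Fix(\phi)}2^{\nu(O)-1}\,m_k(O)\ \ge\ |\Theta(\phi)|\,k-C.
\end{equation}
In particular, counting with multiplicity:
\begin{itemize}
\item[(i)] for each prime $p$ there are at least $|\Theta(\phi)|p-C$ orbits of minimal period $p$;
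\item[(ii)] for each $k$ the map $\phi^k$ has at least $2|\Theta(\phi)|k-2C$ fixed points.
\end{itemize}
\end{thm}

Nothing is assumed about the quantum homology or the minimal Chern number of $M$, and no condition on higher order terms of the Birkhoff normal form is imposed. For weakly monotone $M$ the Floer theory we use is classical. For other manifolds we rely on its construction by Bai and Xu \cite{bx}.

The slope in (i) cannot be improved. Take $\psi$ with $\alpha'>0$ and $\alpha(\pm1)$ irrational. Given $p$, a perturbation supported away from the poles breaks each circle of period $p$ into exactly two nondegenerate orbits. This leaves at most $|\Theta(\psi)|p+2$ orbits of period $p$, and changes neither $\Theta$ nor $C$. Taking the product with a generic unitary map of $\CP^{n-1}$ multiplies both the twist and the number of orbits by $n$.

Write $P(T)$ for the number of geometrically distinct periodic orbits of minimal period at most $T$.

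\begin{cor}\label{growth}
If all iterates of $\phi$ are nondegenerate and $\Theta(\phi)\neq0$, then
$$
\limsup_{T\to\infty}\frac{P(T)\sqrt{\log T}}{T^2}>0.
$$
\end{cor}

On $\CP^n$ there is a second twist condition, which requires neither multiplicities nor isolated fixed points and which gives the full quadratic rate. Normalize $\omega$ by $[\omega]=2c_1$. For $z\in\Fix(\phi^k)$ set $\rho(z)=(\mathcal A(z)-\Delta(z))/k$, where $\mathcal A$ and $\Delta$ are the action and mean index of the $k$-periodic orbit through $z$. This is the augmented action of \cite{gg1} per unit time. It depends neither on $k$ nor on a capping. For an interval $I$ disjoint from $\rho(\Fix(\phi))$, let $L(I)$ be the total fixed point index of the set of fixed points at which $\rho$ lies below $I$.

\begin{thm}\label{cpn}
There is a constant $c_n$ with the following property. Let $\phi$ be any Hamiltonian diffeomorphism of $\CP^n$, and let $I$ be an interval as above with $L(I)\notin\{0,n+1\}$. Then, for every $k$, each open subinterval of $I$ of length $c_n/k$ meets $\rho(\Fix(\phi^k))$. Consequently,
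$$
\limsup_{T\to\infty}\frac{P(T)}{T^2}\ge\frac{3|I|}{\pi^2c_n}.
$$
\end{thm}

For example, Theorem \ref{cpn} applies whenever $\phi$ has exactly $n+1$ fixed points, all nondegenerate, and $\rho$ is not constant on them. The maps $\psi$ show that the order $1/k$ is optimal.

\begin{rem}
Theorem \ref{main} is a quantitative resonance relation. If the multiplicity-weighted count of $\Fix(\phi^k)$ is $o(k)$ along even one sequence of iterates, then $\sum\ind(x)\Delta(x)=0$ modulo $2N$. Our results do not settle the Hofer--Zehnder conjecture for general manifolds, since $\Theta$ and $L$ are signed sums to which extra fixed points can contribute zero. We also do not know whether the upper limits above can be replaced by lower limits.
\end{rem}

\subsection{On the proof of Theorem \ref{main}}

Rotation of loops gives an action of $\Z/k$ on the Floer theory of $\phi^k$, \cite{ps}. The arguments in \cite{sh,bswx} use this action through Smith theory in characteristic $p$, and so are tied to prime powers. We work in characteristic zero. There, \c{C}ineli and Ginzburg \cite{cg} computed the supertrace of the generator $g$ on local Floer homology and, for aspherical manifolds, on filtered Floer homology. That supertrace is bounded in $k$. Their computation, combined with Shelukhin's bound on the boundary depth, is what underlies Theorem \ref{cpn}.

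For Theorem \ref{main} we consider instead the supertrace of $g$ on the \emph{image of the differential}. This is not a homotopy invariant, but its jumps are compensated by jumps in the indices of the fixed points. The reason is that near a given Hamiltonian only trajectories of small energy account for these jumps, and such trajectories respect an integer grading even when the whole complex has none. The result is an exact formula, Proposition \ref{trace}, by which the supertrace equals $-\Theta(\phi)k+O(1)$. Since a single orbit $O$ contributes at most $2^{\nu(O)-1}$, there must be many orbits. The deformation argument is in the spirit of the orbit index of Mallet-Paret and Yorke \cite{my}.

\section{Background, definitions and conventions}

\subsection{Periodic orbits}

A Hamiltonian $H\colon\R/\Z\times M\to\R$ generates a flow through the equation $i_{X_H}\omega=-dH_t$, and $\phi=\phi_H$ is its time one map. We identify $\Fix(\phi^k)$ with the compact set of contractible $k$-periodic orbits of this flow. It lies in the space $\mathcal L_k$ of contractible loops $\R/k\Z\to M$, which we give the $C^0$-metric. The time shift $t\mapsto t+1$ defines an isometry $\sigma$ of $\mathcal L_k$.

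As $\pi_1(M)$ is torsion-free, a loop is contractible whenever one of its iterates is. In particular, the loops fixed by $\sigma$ are the iterates $y^k$ of loops $y\in\mathcal L_1$. We make no other use of the assumption on $\pi_1(M)$. Hence, on an arbitrary closed symplectic manifold, Theorem \ref{main} holds for every $k$ such that no nontrivial element of $\pi_1(M)$ has order dividing $k$.

A \emph{capping} of a loop is a spanning disc, taken up to spheres on which both $\omega$ and $c_1$ vanish. Capped loops form a covering space of $\mathcal L_k$, to which $\sigma$ lifts by rotating the discs. The action of a capped loop $\bar x=(x,u)$ is $\mathcal A_H(\bar x)=\int H_t(x(t))\,dt-\int_u\omega$.

\subsection{The Conley--Zehnder and mean indices}

We use the indices of \cite{sz}, normalized so that $\mu=j-n$ at a critical point of Morse index $j$ of a small Morse function. The mean index is continuous under perturbation, and
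\begin{equation}\label{indices}
\Delta(\bar x^k)=k\Delta(\bar x),\qquad |\mu(\bar x)-\Delta(\bar x)|\le n.
\end{equation}
Attaching a sphere $A$ to the capping subtracts $2c_1(A)$ from both indices and $\omega(A)$ from the action. The \emph{degree} of a nondegenerate capped orbit is $|\bar x|=\mu(\bar x)+n$, and $\ind(x)=(-1)^{|\bar x|}$. The words even and odd refer to the degree.

\subsection{Floer complexes of iterates}\label{floer}

Let $\Lambda_0$ be the ring of series $\sum a_iq^{\lambda_i}$ with $a_i\in\Q$ and $0\le\lambda_i\to\infty$. It is a complete valuation ring. Denote its maximal ideal by $\fm$ and its field of fractions by $\Lambda$.

Fix a compatible almost complex structure. When $\phi^k$ is nondegenerate, a choice of auxiliary data gives a $\Z/2$-graded complex $\CF(H,k)$, freely generated over $\Lambda_0$ by $\Fix(\phi^k)$. We need the properties below. See \cite{hs,sz} for the classical construction, and \cite{bx}, in particular Theorems A, B and K there, for the general case. A \emph{solution} may be broken and may carry sphere bubbles.

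\medskip
\noindent{\bf Differential:} The matrix entries of $\partial$ are sums of terms $aq^E$. Each term comes from a class of cylinders of index one containing a solution of Floer's equation. The exponent $E>0$ is the drop in action, which is the energy of the solution.

\medskip
\noindent{\bf Continuation:} If $|H-H'|\le\eta/k$, linear interpolation gives a chain map $f\colon\CF(H,k)\to\CF(H',k)$. Each of its terms $aq^E$ comes from a class of index zero containing a solution of the continuation equation. Here $E$ is $\eta$ plus the drop in action, and so it bounds the energy from above. Up to homotopy over $\Lambda_0$, these maps are independent of choices and compatible with composition, under which the constants $\eta$ add. For $H'=H$ and $\eta=0$, the map $f$ is the identity modulo $\fm$, and is homotopic to the identity if the auxiliary data at the two ends agree.

\medskip
\noindent{\bf Rotation:} The shift $\sigma$ identifies $\CF(H,k)$ with the complex defined by the shifted data. Following it by a continuation map with $\eta=0$ gives an automorphism $g_0$ of $\CF(H,k)$. Up to homotopy, $g_0$ commutes with continuation maps and $g_0^k=1$. Modulo $\fm$, it is the signed permutation of the generators induced by $\sigma$, whose $k$-th power is the identity. The sign at an iterated fixed point is computed in \cite{cg}:
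\begin{equation}\label{sign}
g_0x^k=(-1)^{\mu(x^k)-\mu(x)}x^k\mod\fm.
\end{equation}

We replace $g_0$ by $g=g_0(g_0^k)^{-1/k}$, defined by the binomial series in $g_0^k-1$. The series converges because $g_0^k=1$ modulo $\fm$. Then $g$ is a chain map with $g^k=1$, and it agrees with $g_0$ both modulo $\fm$ and on homology.

\medskip
\noindent{\bf Small Morse functions:} The homology of $\CF(H,k)\otimes\Lambda$ has the same dimension as $\mathrm H_*(M;\Q)$. If $H$ is a sufficiently small multiple of a Morse--Smale function, then $\Fix(\phi^k)$ is its critical set. After each generator $x$ is multiplied by $q^{-kH(x)}$, the matrix of $\partial$ is the Morse differential modulo $\fm$.

\medskip
\noindent{\bf Local Floer homology:} An isolated orbit $z\in\Fix(\phi^k)$ splits, under a small perturbation, into nondegenerate orbits. These orbits and the trajectories near $z$ form a complex over $\Q$ with homology $\HF^{\loc}(z)$. A capping $\bar z$ grades it by degree, and $\HF^{\loc}_j(\bar z)=0$ unless $|j-n-\Delta(\bar z)|\le n$, \cite{gg2}.

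\medskip
We will also use the next two standard facts.

\begin{lem}\label{bounded}
For $x\in\Fix(\phi)$, the dimension of $\HF^{\loc}(x^k)$ is bounded as $k$ ranges over the integers for which $x$ is isolated in $\Fix(\phi^k)$.
\end{lem}

\begin{proof}
By \cite[Theorem 1.1]{gg2}, the dimension of the local Floer homology over $\Z/2$ of an isolated fixed point is unchanged by passing to the $l$-th iterate, provided that no eigenvalue other than $1$ is an $l$-th root of unity. Let $k_0$ be the least common multiple of the orders of those eigenvalues of $D\phi_x$ which are $k$-th roots of unity. The cited theorem applies to $\phi^{k_0}$ and $l=k/k_0$, and only finitely many values of $k_0$ occur. Finally, the dimension over $\Z/2$ bounds the dimension over $\Q$.
\end{proof}

\begin{lem}\label{local}
Let $H_0$ be any Hamiltonian, and let $U\subset\mathcal L_k$ be a neighborhood of $\Fix(\phi_{H_0}^k)$. There are a $\delta>0$ and a convex $C^\infty$-neighborhood $\mathcal V$ of $H_0$ with the following property. Every Floer or continuation solution of energy less than $\delta$, for Hamiltonians in $\mathcal V$, has no bubbles and is a path in $U$, endpoints included.
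\end{lem}

\begin{proof}
Bubbles are excluded once $\delta$ is less than the least energy of a nonconstant holomorphic sphere. If the other assertion failed, there would be solutions $u_i$, with energies tending to zero and Hamiltonians tending to $H_0$, and numbers $s_i$ such that $u_i(s_i,\cdot)$ stays a definite distance from $\Fix(\phi_{H_0}^k)$. Since no bubbling can occur, a subsequence of $u_i(s+s_i,t)$ converges on compact sets. The limit has zero energy, so it is an orbit of $H_0$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Complexes which are graded at low energy}

A \emph{$\delta$-graded complex} is a finitely generated free $\Z/2$-graded complex $C$ over $\Lambda_0$, together with a decomposition $C/q^\delta C=\bigoplus_{j\in\Z}C_j$ which refines the parity and satisfies $\partial C_j\subset C_{j-1}$. Each $C_j$ is free over the local ring $\Lambda_0/q^\delta$. Set
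$$
e(C)=\rk\partial|_{\odd}-\rk\partial|_{\even}+\sum_j(-1)^j(j-n)\rk C_j,
$$
where the ranks of $\partial$ are taken over $\Lambda$.

\begin{lem}\label{short}
If the homology of $C$ is annihilated by $q^\beta$ and $2\beta<\delta$, then $e(C)=0$.
\end{lem}

\begin{proof}
Matrices over $\Lambda_0$ and its quotients have a unique Smith normal form. The nonzero invariant factors of $\partial$ describe the torsion in homology, so they are powers $q^\lambda$ with $\lambda\le\beta$. All of them survive modulo $q^\delta$. Let $b_j$ be the number of them belonging to $\partial_j\colon C_j\to C_{j-1}$. Then
$$
\rk\partial|_{\odd}-\rk\partial|_{\even}=-\sum_j(-1)^jb_j.
$$
Choose bases in which $\partial_j$ is diagonal. Since $\partial_j\partial_{j+1}=0$, there are $b_j$ rows of $\partial_{j+1}$ which vanish modulo $q^{\delta-\beta}$. As $\beta<\delta-\beta$, the map $\partial_{j+1}$ still has $b_{j+1}$ nonzero invariant factors modulo $q^{\delta-\beta}$. Hence $b_j+b_{j+1}\le\rk C_j$.

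The complex $C\otimes\Lambda$ is acyclic, so $2\sum b_j=\sum\rk C_j$ and all these inequalities are equalities. Therefore
$$
\sum_j(-1)^j(j-n)\rk C_j=\sum_j(-1)^j(j-n)(b_j+b_{j+1})=\sum_j(-1)^jb_j.\qedhere
$$
\end{proof}

\begin{lem}\label{cone}
Let $f\colon C\to C'$ be a chain map of $\delta$-graded complexes which preserves parity and, modulo $q^\delta$, preserves degree. Suppose that $q^{2\eta}$ annihilates the kernel and cokernel of $f$ on homology, and that $8\eta<\delta$. Then $e(C)=e(C')$.
\end{lem}

\begin{proof}
The mapping cone $K$ of $f$ is $\delta$-graded by $K_j=C'_j\oplus C_{j-1}$, and its homology is annihilated by $q^{4\eta}$. So $e(K)=0$ by Lemma \ref{short}.

Over $\Lambda$, the map $f$ is an isomorphism on homology. It follows that
$$
\rk\partial|_{K_{\odd}}=\rk\partial|_{C'_{\odd}}+\rk\partial|_{C_{\even}}+\dim\mathrm H_{\even}(C\otimes\Lambda),
$$
and similarly with the parities exchanged. Let $\chi$ be the Euler characteristic of $C$. The two ranks in $e(K)$ thus contribute the corresponding part of $e(C')-e(C)$, plus $\chi$. Because the degrees of $C$ are raised by one in $K$, the sum over $j$ contributes the remaining part of $e(C')-e(C)$, minus $\chi$. Hence $e(K)=e(C')-e(C)$.
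\end{proof}

\subsection{A locally constant trace}

Fix $k$ and a Hamiltonian $H_0$, possibly degenerate, for which $Z=\Fix(\phi_{H_0}^k)$ is totally disconnected.

\begin{lem}\label{caps}
There are a $\sigma$-invariant open set $U\supset Z$ and a continuous $\sigma$-equivariant choice of cappings for the loops in $U$. The capping of each loop $y^k\in U$ can be taken to be the iterate of a capping of $y$ which depends continuously on $y$.
\end{lem}

\begin{proof}
Let $z\in Z$ have minimal period $d$, and cap it by iterating a capping of the underlying $d$-periodic loop. A small ball $B$ about $z$ is contractible and $\sigma^d$-invariant, and $B,\sigma B,\dots,\sigma^{d-1}B$ are disjoint. The capping extends uniquely to a continuous equivariant choice on their union $W_z$. If $W_z$ contains a loop $y^k$, then $d=1$. The pointwise geodesic homotopy from $z$ to $y^k$ then consists of iterated loops, so the capping of $y^k$ is of the required kind.

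Since $Z$ is compact and totally disconnected, it is a disjoint union of finitely many compact invariant sets, each lying in some $W_z$. Let $U$ be a union of disjoint invariant neighborhoods of these sets, each inside the corresponding $W_z$.
\end{proof}

Use these cappings from now on, and take $\delta$ and $\mathcal V$ from Lemma \ref{local}. Shrink $\mathcal V$ so that any two of its elements differ by at most $\eta/k$, where $8\eta<\delta$. Let $H\in\mathcal V$ be such that $\phi_H^k$ is nondegenerate, and put $C=\CF(H,k)$. Its generators now have integer degrees and real actions.

A path in $U$ carries the chosen capping at one end to the chosen capping at the other. So, if $aq^Ey$ is a term of $\partial x$ with $E<\delta$, then
\begin{equation}\label{tame}
|y|=|x|-1\quad\text{and}\quad E=\mathcal A_H(x)-\mathcal A_H(y).
\end{equation}
The same holds for $g_0$, with $|y|=|x|$. This property of $g_0$ passes to sums, compositions and limits, and hence to $g$. Thus $C$ is $\delta$-graded and $g$ preserves the grading.

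The idempotents of $\Q[\Z/k]$ split $C$ into $\delta$-graded subcomplexes
$$
C=\bigoplus_{r|k}C^{(r)},\qquad C^{(r)}=\ker\Phi_r(g),
$$
where $\Phi_r$ is the $r$-th cyclotomic polynomial. We use the same notation for any module on which $g$ acts. Let $w_r$ be the average of the primitive $r$-th roots of unity. Then $|w_r|=1/\deg\Phi_r$ if $r$ is square-free, and $w_r=0$ otherwise.

The polynomial $\Phi_r$ is irreducible over $\Lambda$, since a monic factorization would be defined over $\Lambda_0$ and could be reduced modulo $\fm$. Hence every finite-dimensional representation $W$ of $\Z/k$ over $\Q$ or $\Lambda$ satisfies
\begin{equation}\label{char}
\tr(g|W)=\sum_{r|k}w_r\dim W^{(r)}.
\end{equation}
Define
$$
s_k(H)=\tr\big(g\,|\,\partial C_{\odd}\otimes\Lambda\big)-\tr\big(g\,|\,\partial C_{\even}\otimes\Lambda\big)
$$
and $e_k(H)=\sum_{r|k}w_r\,e(C^{(r)})$. By \eqref{char} and \eqref{sign},
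\begin{equation}\label{ek}
\begin{aligned}
e_k(H)&=s_k(H)+\sum_j(-1)^j(j-n)\tr\big(g\,|\,(C/\fm C)_j\big)\\
&=s_k(H)+\sum_{x\in\Fix(\phi_H)}\ind(x)\,\mu(\bar x^k).
\end{aligned}
\end{equation}

\begin{prop}\label{constant}
The number $e_k(H)$ is the same for all $H\in\mathcal V$ with $\phi_H^k$ nondegenerate, and for all auxiliary data.
\end{prop}

\begin{proof}
Let $f\colon C\to C'$ and $f'\colon C'\to C$ be continuation maps between two such complexes. By Lemma \ref{local}, they preserve degrees modulo $q^\delta$. On homology they commute with $g$, and both compositions are multiplication by $q^{2\eta}$. So the component $C^{(r)}\to C'^{(r)}$ of $f$ satisfies the hypotheses of Lemma \ref{cone}, and $e(C^{(r)})=e(C'^{(r)})$ for each $r$.
\end{proof}

In particular, taking $H_0=H$ shows that $s_k(H)$ does not depend on the auxiliary data.

\subsection{A Lefschetz formula for the image of the differential}

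To make Proposition \ref{constant} global, we need paths along which its hypothesis holds.

\begin{lem}\label{path}
For a generic path of Hamiltonians $H_\tau$, $\tau\in[0,1]$, each set $\Fix(\phi_{H_\tau}^k)$ is countable, and hence totally disconnected.
\end{lem}

\begin{proof}
Consider a symplectic germ $w\mapsto Aw+Q(w,w)+O(|w|^3)$ at the origin of $\R^{2n}$. Suppose that fixed points $w_i\neq0$ converge to $0$, and let $v$ be a limit point of $w_i/|w_i|$. Then $Av=v$, so $\omega((A-1)w,v)=0$ for all $w$. Pairing the fixed point equation with $v$ and dividing by $|w_i|^2$ gives $\omega(Q(v,v),v)=0$.

In the symplectic group, the condition $\dim\ker(A-1)=l$ has codimension $l(l+1)/2$. When $l=1$, the equation $\omega(Q(v,v),v)=0$ is a further nontrivial condition. Indeed, composing with the time one map of a cubic form $h$ changes its left side by $\pm3h(v)$. Being a fixed point has codimension $2n$. So the $2$-jets of symplectic maps at nonisolated fixed points lie in a finite union of submanifolds of codimension at least $2n+2$.

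Now write $\phi_\tau=\phi_{H_\tau}$, and suppose that $z,\phi_\tau(z),\dots,\phi_\tau^{d-1}(z)$ are distinct. Composing $\phi_\tau$ with Hamiltonian diffeomorphisms supported near $z$ moves the $2$-jet of $\phi_\tau^d$ at $z$ in every direction in the space of symplectic $2$-jets. Since $[0,1]\times M$ has dimension $2n+1$, parametric transversality shows that a generic path avoids the submanifolds above at all such pairs $(\tau,z)$. For such a path, each point of minimal period $d$ is isolated in $\Fix(\phi_\tau^d)$. There are therefore only countably many for each $d|k$.
\end{proof}

\begin{prop}\label{trace}
If $\phi_H^k$ is nondegenerate, then
\begin{equation}\label{lef}
s_k(H)=k\,s_1(H)-\sum_{x\in\Fix(\phi_H)}\ind(x)\big(\mu(\bar x^k)-k\mu(\bar x)\big).
\end{equation}
Moreover, $s_1(H)+\sum_x\ind(x)\mu(\bar x)=0\mod 2N$.
\end{prop}

\begin{proof}
Let $D(H)$ be the left side of \eqref{lef} minus the right side. It does not depend on the cappings. Near any $H_0$ for which $\Fix(\phi_{H_0}^k)$ is totally disconnected, Lemma \ref{caps} gives compatible cappings in periods $k$ and $1$, and \eqref{ek} gives
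$$
D(H)=e_k(H)-k\,e_1(H).
$$
By Proposition \ref{constant}, $D$ takes a single value on those Hamiltonians near $H_0$ whose $k$-th iterate is nondegenerate. Such Hamiltonians are dense, so this value is locally constant along any path as in Lemma \ref{path}. There is such a path from a small perturbation of $H$ to a small perturbation of any other Hamiltonian. Hence $D(H)=D(F)$, where $F$ is a small multiple of a Morse--Smale function.

For $F$, use the constant cappings. Then $\mu(\bar x^k)=\mu(\bar x)$, so $g=1$ modulo $\fm$. The summands $C^{(r)}$ with $r>1$ have rank zero, and $g=1$. In each parity, the rank of $\partial$ is at least that of the Morse differential, since rank cannot increase on reduction modulo $\fm$. The two homologies have the same dimension, so the ranks agree. Therefore $e_k(F)$ can be computed from the Morse complex. The telescoping sum in the proof of Lemma \ref{short} and Poincar\'e duality give
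$$
e_k(F)=\sum_j(-1)^j(j-n)\dim\mathrm H_j(M;\Q)=0.
$$
Likewise $e_1(F)=0$, and so $D(F)=0$.

The class of $e_1(H)$ modulo $2N$ is also independent of the cappings. The same deformation shows that it equals that of $e_1(F)=0$, which is the second assertion.
\end{proof}

\subsection{The twist and the count of orbits}\label{count}

Suppose now only that $\phi=\phi_H$ has finitely many fixed points. Cap them, let $H'$ be a sufficiently small nondegenerate perturbation of $H$, and give its orbits the nearby cappings. Define
$$
\Theta(\phi)=\sum_{x\in\Fix(\phi)}\ind(x)\Delta(\bar x)-e_1(H').
$$
By Proposition \ref{constant}, this is independent of $H'$. It is independent of the cappings as well, because recapping $x$ by $A$ subtracts $2c_1(A)\ind(x)$ from both the sum and $e_1(H')$. For nondegenerate $\phi$ we may take $H'=H$, which recovers \eqref{twist}. The second assertion of Proposition \ref{trace} gives \eqref{cong}.

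Let $\Fix(\phi^k)$ be finite. Apply the constructions above to $H_0=H$, taking for $U$ a union of small disjoint balls of equal radius about the points of $\Fix(\phi^k)$. Choose $H'$ close to $H$ with nondegenerate $k$-th iterate, and put $C=\CF(H',k)$. By Proposition \ref{trace} we have $e_k(H')=k\,e_1(H')$, and so
\begin{equation}\label{start}
k\,\Theta(\phi)=\sum_{x\in\Fix(\phi)}\ind(x)\Delta(\bar x^k)-e_k(H').
\end{equation}

\subsubsection{Passing to local Floer homology}

For a generator $y$ in the ball about $z$, set $a(y)=\mathcal A_{H'}(y)-\mathcal A_H(z)$. We may assume that $|a(y)|<\delta/4$. Let $\widehat C\subset C\otimes\Lambda$ be the $\Lambda_0$-span of the elements $q^{-a(y)}y$.

Terms of $\partial$ with exponent less than $\delta$ stay in one ball, and such terms of $g$ pass from a ball to its image under $\sigma$. By \eqref{tame}, these terms have exponent zero in the new basis. All other terms have exponent greater than $\delta/2$. Hence $\partial$ and $g$ preserve $\widehat C$, and $G=\widehat C/\fm\widehat C$ is the direct sum of the local Floer complexes. It is $\Z$-graded, and its homology is
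$$
V=\bigoplus_{z\in\Fix(\phi^k)}\HF^{\loc}(z).
$$
The map $g$ permutes these summands as $\sigma$ permutes the orbits.

Rescaling does not change diagonal matrix entries, so $g$ has the same trace on $G_j$ as on $(C/\fm C)_j$. For the same reason, \eqref{sign} and the Hopf trace formula give the local supertrace identity of \cite{cg}:
\begin{equation}\label{super}
\sum_j(-1)^j\tr\big(g\,|\,\HF_j^{\loc}(\bar x^k)\big)=\ind(x),\qquad x\in\Fix(\phi).
\end{equation}
Put $s^{\loc}=\tr(g|\partial G_{\odd})-\tr(g|\partial G_{\even})$. Since
$$
\tr(g|G_j)=\tr(g|\partial G_j)+\tr(g|\partial G_{j+1})+\tr(g|V_j),
$$
the first line of \eqref{ek} becomes
$$
e_k(H')=s_k(H')-s^{\loc}+\sum_j(-1)^j(j-n)\tr(g|V_j).
$$
Only the iterated fixed points contribute to $\tr(g|V_j)$. Substituting this and \eqref{super} into \eqref{start}, we get
$$
k\,\Theta(\phi)=s^{\loc}-s_k(H')+\sum_{x\in\Fix(\phi)}\sum_j(-1)^j\big(\Delta(\bar x^k)-j+n\big)\tr\big(g\,|\,\HF_j^{\loc}(\bar x^k)\big).
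$$
As $g$ has finite order, each trace is bounded in absolute value by the corresponding dimension. The bound on the degrees of local Floer homology now yields
\begin{equation}\label{almost}
k\,|\Theta(\phi)|\le|s_k(H')-s^{\loc}|+n\sum_{x\in\Fix(\phi)}m_k(x).
\end{equation}

\subsubsection{The contribution of one orbit}

Fix $r|k$. In each parity, the rank of $\partial$ on $C^{(r)}\otimes\Lambda$ is at least its rank on $G^{(r)}$. The total rank of a differential is at most half the dimension of the complex, so the two excesses add up to at most $\frac12\dim V^{(r)}$. By \eqref{char},
\begin{equation}\label{half}
|s_k(H')-s^{\loc}|\le\frac12\sum_{\substack{r|k\\ r\text{ square-free}}}\frac{\dim V^{(r)}}{\deg\Phi_r}.
\end{equation}
The $r$-th term is the multiplicity of $\zeta_r=e^{2\pi i/r}$ as an eigenvalue of $g$ on $V$.

Let $O$ be an orbit of minimal period $d$, and let $z\in O$. The part of $V$ belonging to $O$ is $\bigoplus_{i=0}^{d-1}g^i\HF^{\loc}(z)$. The multiplicity of $\zeta_r$ on this space equals the multiplicity of $\zeta_r^d$ as an eigenvalue of $g^d$ on $\HF^{\loc}(z)$. The order of $\zeta_r^d$ is $r/\gcd(r,d)$, so at most $2^{\nu(O)}$ square-free values of $r$ give the same number $\zeta_r^d$. Thus $O$ contributes at most $2^{\nu(O)}m_k(O)$ to the sum in \eqref{half}.

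Together with \eqref{almost}, this gives
$$
k\,|\Theta(\phi)|\le\sum_{O\subset\Fix(\phi^k)\smallsetminus\Fix(\phi)}2^{\nu(O)-1}m_k(O)+\Big(n+\frac12\Big)\sum_{x\in\Fix(\phi)}m_k(x).
$$
By Lemma \ref{bounded}, the last term is bounded by a constant depending only on the germs of $\phi$ at its fixed points. This proves \eqref{ineq}. Assertion (i) is the case $k=p$, and (ii) follows because $O$ contains at least $2^{\nu(O)}$ points. The proof of Theorem \ref{main} is complete. \qed

\subsection{Proof of Corollary \ref{growth}}

Let $R(k)$ be the number of orbits in $\Fix(\phi^k)$. Counting pairs consisting of an orbit and a multiple of its minimal period gives
\begin{equation}\label{sum}
\sum_{k\le T}R(k)=\sum_{l\ge1}P(T/l).
\end{equation}
Let $\nu(k)$ be the number of distinct prime factors of $k$. Theorem \ref{main} gives $R(k)\ge2^{1-\nu(k)}(|\Theta(\phi)|k-C)$. By Selberg's theorem \cite{se}, the sum $\sum_{k\le T}2^{-\nu(k)}$ is asymptotic to a positive multiple of $T/\sqrt{\log T}$. Summing over $T/2<k\le T$, we see that for large $T$ the left side of \eqref{sum} is at least a positive multiple of $T^2/\sqrt{\log T}$.

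Suppose that $P(T)=o(T^2/\sqrt{\log T})$. On the right side of \eqref{sum}, the terms with $l\le\sqrt T$ would add up to $o(T^2/\sqrt{\log T})$, and the others to $O(T^{3/2})$. This is a contradiction. \qed

\section{Proof of Theorem \ref{cpn}}

\subsection{Floer theory on $\CP^n$}

Here we use the $\Z$-graded Floer complex over $\Q$ generated by all capped $k$-periodic orbits. It is finite-dimensional in each degree, and recapping makes it periodic with period $2(n+1)$. Its homology is $\Q$ in each even degree and zero in each odd degree.

The cap product with the hyperplane class is a chain map of degree $-2$ which does not increase action and is invertible on homology. The map $g_0$ preserves degree and does not increase action. It is the identity on homology, as one sees by continuation to a small Morse function.

We also use \cite[Theorem B]{sh}, by which the boundary depth is uniformly bounded on a closed monotone manifold with semisimple even quantum homology. For $\CP^n$ it provides a constant $\beta_n$, independent of the Hamiltonian, such that every boundary of action at most $t$ has a primitive of action at most $t+\beta_n$. Set $c_n=2n+5+\beta_n$.

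\subsection{A gap and the resulting contradiction}

Suppose that an interval $(a,a+c_n)\subset kI$ contains no value of $k\rho$ on $\Fix(\phi^k)$. After a small one-periodic perturbation of $H$, we may assume the following:
\begin{itemize}
\item $\phi^k$ is nondegenerate;
\item $k\rho=\mathcal A-\Delta$ takes no value in $(a+1,a+c_n-1)$ on $\Fix(\phi^k)$;
\item the indices of the fixed points of $\phi$ with $k\rho\le a+1$ add up to the original number $L(I)$.
\end{itemize}
Let $C^-$ be spanned by the capped $k$-periodic orbits with $k\rho\le a+1$. By \eqref{indices}, the differential, $g_0$ and the cap product each increase $k\rho$ by at most $2n+2$. Hence they all preserve $C^-$, and so does recapping.

The homology of $C^-$ injects into the Floer homology. Indeed, a cycle in $C^-$ of Conley--Zehnder index $j$ has action at most $a+1+j+n$. If it is a boundary, then it has a primitive of action at most $a+1+j+n+\beta_n$. A generator of index $j+1$ outside $C^-$ has action at least $a+c_n+j-n$, which is larger. So the primitive lies in $C^-$.

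The image of $\mathrm H_*(C^-)$ is a graded subspace invariant under the cap product and under recapping. It is therefore either zero or everything. Now apply the Hopf trace formula to $g_0$ over one period of degrees. On $\mathrm H_*(C^-)$, the alternating sum of traces is $0$ or $n+1$. On $C^-$, only terms of zero energy lie on the diagonal, so by \eqref{sign} this sum is $L(I)$. This contradicts the hypothesis, and the first assertion of Theorem \ref{cpn} follows.

\subsection{Quadratic growth}

Since $\rho$ is constant along each orbit, the first assertion gives $R(k)\ge|I|k/c_n-1$ for every $k$. By \eqref{sum},
$$
\sum_{l\ge1}P(T/l)\ge\frac{|I|}{2c_n}T^2-O(T).
$$
If $\lambda=\limsup P(T)/T^2$ is finite, then the left side is at most $(\lambda\pi^2/6+o(1))T^2$. Hence $\lambda\ge3|I|/(\pi^2c_n)$, and the proof of Theorem \ref{cpn} is complete. \qed

\end{document}
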